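\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Capp}{\operatorname{Cap}}
\newcommand{\vir}{\mathrm{vir}}
\renewcommand{\hat}{\widehat}

\title[The blowup formula for Donaldson invariants]{The blowup formula for Donaldson invariants with arbitrary simple gauge group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the blowup formula for Donaldson invariants predicted by Mari\~no--Moore and Losev--Nekrasov--Shatashvili, for all simple gauge groups and all smooth projective surfaces, in the stable range. The invariants are defined by virtual classes on moduli of principal bundles over bubbled surfaces. The blowup factor is a theta function on the coroot lattice, which the root system determines through two explicit recursions. The proof uses a degeneration to replace the exceptional curve by an insertion at a point, and computes that insertion by localization.
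\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\hat X$ be the blowup of a four-manifold $X$ at a point, with exceptional class $E$. For the gauge groups $SU(2)$ and $SO(3)$, Fintushel and Stern \cite{FS} showed that inserting $e^{tE}$ in a Donaldson invariant of $\hat X$ amounts to inserting a universal series in the point class in an invariant of $X$. The series is essentially a Weierstrass sigma function. Moore and Witten \cite{MW} identified the underlying elliptic curve with the Seiberg--Witten curve. Mari\~no--Moore \cite{MM} and Losev--Nekrasov--Shatashvili \cite{LNS} then predicted a formula for groups of higher rank, in which the sigma function becomes a theta function on the coroot lattice (see also \cite{EGM}). We prove this formula on projective surfaces, by one argument for all simple groups.

\subsubsection{Relation to earlier work}
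All the proofs that we know of concern groups of type $A$.
\begin{enumerate}
\item For smooth four-manifolds, rank one is treated in \cite{FS}. Culler \cite{Cu} treated the $PU(3)$ case of Kronheimer's invariants \cite{Kr}.
\item For projective surfaces, Nakajima and Yoshioka \cite{NY1,NY2} proved the formula for vector bundles of any rank, by wall-crossing for torsion-free sheaves. See also \cite{KT}.
\end{enumerate}
On $\C^2$, Braverman and Etingof \cite{BE} identified the leading term of the instanton partition function of any simple group with the Seiberg--Witten prepotential. Keller and Song \cite{KS} extrapolated the recursion of \cite{NY1} to arbitrary groups.

Our moduli spaces are algebraic versions of the bubble tree compactification of gauge theory \cite{Fe}. Rank two bundles on trees of surfaces were studied by Markushevich--Tikhomirov--Trautmann \cite{MTT} and Chen \cite{Ch}. The idea of removing bubbling by passing to monads on $\C^2$ and blowing up is due to Buchdahl \cite{Bu}. We prove the properties of these spaces that we need.

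\subsubsection{Summary of the results}
We show that the Taylor coefficients of the theta function are polynomials in the expectation values of the Casimirs (Theorem~\ref{thm:poly}). We then show that these polynomials give the blowup formula (Theorem~\ref{thm:main}). The group, the topological type of the bundle and the projective surface are arbitrary.

The scope is limited in three ways. Our invariants are algebro-geometric, and we do not compare them with a gauge-theoretic definition. When strictly semistable bundles exist, we define them only in a stable range. Finally, point classes are allowed for all Casimirs, but classes in $H^2$ are paired only with the quadratic one.

\subsection{The gauge group}
We work over $\C$, and (co)homology has rational coefficients. Let $G$ be a connected algebraic group with simple Lie algebra $\mathfrak g$. Let $T$ be a maximal torus, $\Delta$ the set of roots, $Q^\vee$ the coroot lattice, and $h$ the \emph{dual} Coxeter number. We view $\delta\in\pi_1(G)=X_*(T)/Q^\vee$ as a set of cocharacters. The form on $\mathfrak t$ is normalized by
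\[
\sum_{\alpha\in\Delta}\alpha(a)^2=2h\,(a,a),
\]
so that short coroots have square length $2$. Fix homogeneous generators of the ring of invariant polynomials
\[
A=H^*(BG)=\Q[u_1,\dots,u_r]\subset\Q[\mathfrak t].
\]
Their degrees are at most the Coxeter number. In every type this gives
\begin{equation}\label{eq:deg}
\deg u_i\le 2h-2 .
\end{equation}
For a $G$-bundle $P$, put $c(P)=c_2(\ad P)/2h$. If $P$ comes from a $T$-bundle with Chern class $\xi$, then $c(P)=-(\xi,\xi)/2$. On a proper surface, $n(P)=\int c(P)$ is called the \emph{charge} of $P$.

\subsection{The Donaldson invariants}
Let $X$ be a smooth connected projective surface with an ample class $H$, and let $\hat X$ be its blowup at $x$. Fix a topological type $w\in H^2(X,\pi_1G)$ on $X$ and the type $w+\delta E$ on $\hat X$. A bundle on $\hat X$ is regarded as stable if its restriction to $X\setminus x$ extends to an $H$-stable bundle on $X$.

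In Section~\ref{sec:inv} we define rational numbers
\[
D^{w}_{X,n}(H^dz),\qquad D^{w,\delta}_{\hat X,n}(H^dzE^j),\qquad z\in\operatorname{Sym}H^2(X)\otimes\Q[u_1,\dots,u_r],
\]
as virtual integrals over moduli of stable bundles of charge $n$. A class $\beta\in H^2$ is inserted as the integral $\mu(\beta)$ of $c(P)\beta$ over the surface. Each factor $u_i$ is inserted as a characteristic class of $P$ at its own point. The invariant vanishes unless the insertion has degree
\begin{equation}\label{eq:vd}
2hn-\dim G\cdot\chi(\mathcal O_X),
\end{equation}
where classes in $H^2$ have degree one.

The invariants are defined in the \emph{stable range} $d>b(n)$, where
\[
b(n)=\lfloor\lambda n\rfloor+b_0,\qquad 2\le\lambda<2h,
\]
and $\lambda,b_0$ depend only on $(G,X,H)$. By \eqref{eq:vd}, for fixed $z$ and $j$ this covers all large $n$. If there is no strictly semistable bundle of type $w$, then all $d\ge0$ are allowed.

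\subsection{The theta functions}\label{sec:theta}
Write $\theta=q\,\partial/\partial q$, and write $\partial_m$ for the derivative on $\mathfrak t$ along a cocharacter $m$. Given $F\in q\,\Q(\mathfrak t)[\![q]\!]$, set
\[
c_m=\frac{q^{(m,m)/2}\exp(-\frac12\partial_m^2F)}{\prod_{\alpha\in\Delta}\alpha(a)^{\alpha(m)(\alpha(m)-1)/2}},\qquad
v_m=(m,a)-\partial_m\theta F,
\]
\[
\Theta_\delta(t)=\sum_{m\in\delta}c_me^{tv_m}.
\]

\begin{definition}
The series $F\in q\,\Q(\mathfrak t)[\![q]\!]$ and $U_i\in u_i+q\,\Q(\mathfrak t)[\![q]\!]$ are the solutions of
\begin{align}
\Theta_0(0)\,\theta^2F&=\sum_{m\in Q^\vee}c_mv_m^2,\label{eq:F}\\
\Theta_0(0)\,\theta U_i&=-\sum_{m\in Q^\vee}c_mv_m\,\partial_mU_i.\label{eq:U}
\end{align}
\end{definition}

We have $c_0=1$ and $v_0=0$, while $c_m=O(q)$ for $0\ne m\in Q^\vee$. So these equations are recursions for the coefficients, with unique solutions. They are the contact term equations of \cite{LNS}. The series $F$ turns out to be the instanton part of the Seiberg--Witten prepotential (Remark~\ref{rmk:SW}), and $U_i$ the expectation value of $u_i$ (Proposition~\ref{prop:vev}).

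\subsection{The blowup formula}

\begin{theorem}\label{thm:poly}
For each $\delta\in\pi_1(G)$ there are unique polynomials $B_{\delta,j,k}\in\Q[u_1,\dots,u_r]$, homogeneous of degree $j-2hk$, such that
\begin{equation}\label{eq:B}
\sum_{j,k}B_{\delta,j,k}(U_1,\dots,U_r)\,q^k\frac{t^j}{j!}
=\exp\Big(-\frac{t^2}{2}\theta^2F\Big)\frac{\Theta_\delta(t)}{\Theta_0(0)} .
\end{equation}
Here $j$ and $2hk$ run through the nonnegative integers.
\end{theorem}

\begin{theorem}\label{thm:main}
For all $G,X,H,w,\delta,z,j$, and all $(n,d)$ in the stable range,
\[
D^{w,\delta}_{\hat X,n}(H^dzE^j)=\sum_kD^w_{X,n-k}\big(H^dz\,B_{\delta,j,k}(u_1,\dots,u_r)\big).
\]
\end{theorem}

\begin{example}
Let $G=SL_2$ and $u=(a,a)/2=\alpha^2/4$. The recursions give $F=-2q\alpha^{-2}-5q^2\alpha^{-6}+\cdots$ and $U=u+2q\alpha^{-2}+\cdots$. For $\delta=0$ the series \eqref{eq:B} is
\[
1-2q\frac{t^4}{4!}-8qU\frac{t^6}{6!}-(32qU^2+4q^2)\frac{t^8}{8!}+\cdots.
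\]
This agrees with \cite{FS}, where the point class is $-u$.

For any $G$, the insertion $E^j$ with $\delta=0$ gives zero when $0<j<2h$. When $2h\le j<4h$, only $k=1$ contributes, and
\[
B_{0,j,1}=\sum_{m\in Q^\vee,\ (m,m)=2}(m,a)^j\prod_{\alpha\in\Delta}\alpha(a)^{-\alpha(m)(\alpha(m)-1)/2}.
\]
\end{example}

\subsection{Idea of the proof}
In type $A$ one compactifies by letting the bundle become singular. We let the surface bubble instead. Charge that concentrates at a point is moved to an attached plane, on which the bundle is trivial along the line at infinity. Every boundary point is then a principal bundle, so obstruction theories and characteristic classes are available for any $G$. Sections~\ref{sec:mod} and~\ref{sec:proper} construct these spaces and verify the valuative criterion.

Next we degenerate $\hat X$ so that $E$ moves onto a blown-up plane $\hat\PP^2$. The moduli of framed bundles on this piece is smooth and proper. Integration over it turns $e^{tE}$ into a series with coefficients in $H^*(BG)$, inserted at $x$ (Section~\ref{sec:inv}). This is the local operator whose existence was argued in \cite{MW}.

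The same degeneration applies with $\C^2$ in place of $X$. There the blowup can also be computed by torus localization, following the method of \cite{NY1} (Section~\ref{sec:loc}). One more step is needed, because inserting $f$ and $g$ at two points is not the same as inserting $fg$ at one. The difference is a $q$-deformed product on $A$, and we show that taking expectation values converts it into the ordinary product. The theorems follow in Section~\ref{sec:formula}.

\section{Bundles on bubbled surfaces}\label{sec:mod}

\subsection{Principal bundles on surfaces}\label{sec:facts}
Fix a faithful representation $V$ of $G$, and let $V_P$ be the vector bundle associated with $P$. Its determinant is trivial, and $c_2(V_P)$ is a fixed positive multiple of $c(P)$. Write $\PP^2=\C^2\cup\ell$. A \emph{framing} is a trivialization along $\ell$.

We use Ramanathan's slope stability. Consider the irreducible representations $V'$ whose highest weight is a positive multiple of a fundamental weight. A bundle $P$ on $X$ is stable (resp.\ semistable) if every rank one subsheaf of every $V'_P$ that lies generically in the closed orbit of $\PP(V')$ has negative (resp.\ nonpositive) $H$-degree. Such subsheaves correspond to rational reductions to maximal parabolic subgroups.

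We use the following known facts.
\begin{itemize}
\item[(F1)] The variety $GL(V)/G$ is affine. Hence, on a regular scheme, a $G$-bundle defined outside codimension two extends uniquely outside codimension three. A $G$-bundle that is trivial on a $(-1)$-curve descends to the blowdown.
\item[(F2)] If $P$ is semistable, so is every associated vector bundle, and $P$ is semistable if $\ad P$ is \cite{RR}. Semistable bundles of bounded charge form a bounded family.
\item[(F3)] Let $K=\C(\!(\varpi)\!)$. After a finite extension of $K$, a stable $G$-bundle on $X_K$ extends over all but finitely many points of the special fiber, and is semistable there \cite{Ba,GS}.
\item[(F4)] Let $\mathcal M(l)$ be the moduli of framed torsion-free sheaves on $\PP^2$ of rank $\dim V$ with $c_2=l$. It is empty for $l<0$ and a point for $l=0$. It is smooth, and projective over an affine variety $\mathcal U(l)$ whose points record the double dual and the zero-cycle of singularities. Translations and dilations of $\C^2$ act on both spaces. The dilations grade the ring of $\mathcal U(l)$ positively, with vertex $l[0]$. For $l>0$, the normalized traces of the ADHM matrices give an equivariant \emph{center} map $\mathcal U(l)\to\C^2$. See \cite{Na,NY1}.
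\end{itemize}

Let $B$ be $X$ or $\PP^2$. In the second case we take $x=0$. Let $\pi:\hat B\to B$ be the blowup at $x$, with exceptional curve $E$. If a bundle $P$ is given over $B$ minus finitely many points, its extension $P^\flat$ to $B$ is called the \emph{background}.

\begin{lemma}\label{lem:charge}
\begin{enumerate}
\item The charge of a framed bundle on $\PP^2$ is a nonnegative integer, and is zero only for the trivial bundle.
\item For $P$ on $\hat B$ we have $n(P)\ge n(P^\flat)$, with equality only if $P=\pi^*P^\flat$. If $P^\flat$ varies in a bounded family and $n(P)$ is bounded, then $P$ varies in a bounded family.
\end{enumerate}
\end{lemma}
\begin{proof}
A framed bundle lifts topologically to the simply connected cover of $G$, so its charge is an integer. The rest of (1) follows from (F4) and the affineness of $GL(V)/G$.

For (2), Riemann--Roch shows that $l=c_2(V_P)-c_2(V_{P^\flat})$ is the sum of the lengths of $V_{P^\flat}/\pi_*V_P$ and $R^1\pi_*V_P$. The same holds for the dual. Hence $l\geq 0$ and
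\[
\pi^*V_{P^\flat}(-lE)\subset V_P\subset\pi^*V_{P^\flat}(lE).
\]
The $G$-structure on $V_P$ is determined by its restriction to $\hat B\setminus E$.
\end{proof}

\subsection{Targets and their degenerations}\label{sec:targets}
A \emph{target} over $B$ is a surface $Y\in\{B,\hat B\}$ with finitely many distinct marked points, none on $\ell$. A \emph{cap} is either $\PP^2$ without markings, or $\hat\PP^2$ with all markings on $E$. We use two kinds of families.
\begin{itemize}
\item[(a)] The surface is fixed, and the markings vary over a smooth curve.
\item[(b)] Let $B$ have markings $\mathbf x$ distinct from $x$, and let $Y$ be a cap. Identify $T_xB$ with $\C^2$. Blow up $(x,0)$ in $B\times\mathbb A^1$. If $Y=\hat\PP^2$, blow up also the proper transform of $x\times\mathbb A^1$; the exceptional divisor is $E\times\mathbb A^1$, and the markings of $Y$ give constant sections of it.
\end{itemize}
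In (b), let $s$ be the coordinate on $\mathbb A^1$. The fiber over $s\ne0$ is a target, denoted by $B\#Y$. The fiber over $0$ is the union of $\operatorname{Bl}_xB$ and $Y$, with $\ell\subset Y$ glued to the exceptional curve of $\operatorname{Bl}_xB$.

\subsection{Bubbled surfaces}
Given a target or one of these families, blow up the markings. We call the new $(-1)$-curves \emph{marking curves} and regard them as relative divisors. For a cap we also consider the variant in which $\ell$ is a relative divisor.

A \emph{bubbled surface} $W$ is obtained in two steps.
\begin{enumerate}
\item Take an expansion along the relative divisors and the double curve \cite{Li1,ACFW}. This inserts chains of copies of $\hat\PP^2$.
\item Take a Fulton--MacPherson degeneration \cite{FM,KKO}. That is, repeatedly blow up a smooth point, not on a relative divisor or on $\ell$, and attach a plane to the exceptional curve along its line at infinity.
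\end{enumerate}
The stack of expansions is smooth, of the same dimension as the base of the family. The stack of Fulton--MacPherson degenerations of the interior of the universal expansion is smooth over it, of relative dimension zero. Its charts are the relative Fulton--MacPherson spaces. We denote this stack of bubbled surfaces by $\mathfrak F$.

The components created in (1) and (2) are called \emph{extra}. The components of $W$ form a tree. Its \emph{root} is the component that dominates $X$, or the component that contains $\ell$. When $\ell$ is relative, we mean its outermost copy. Every component $S$ that does not dominate $X$ is a blowup of $\PP^2$ away from a line $\ell_S$. This line is either $\ell$ or the double curve that joins $S$ to its parent. The other double curves on $S$ and the marking curves on $S$ are $(-1)$-curves. We call them the \emph{special curves} of $S$, and use the same term on the root.

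\subsection{The moduli spaces}

\begin{definition}\label{def:adm}
A $G$-bundle $P$ on $W$ is \emph{admissible} if
\begin{enumerate}
\item it is trivial on every double curve and every marking curve;
\item it is nontrivial on every extra component with at most one special curve.
\end{enumerate}
We consider three stacks of pairs $(W,P)$ with $P$ admissible.
\begin{itemize}
\item $M_n(Y)$, for a target over $X$: the charge is $n$ and the background is stable.
\item $N_k(Y)$, for a target over $\PP^2$: the charge is $k$ and $P$ is framed.
\item $\overline N_k(Y)$, for a cap: the same, with $\ell$ a relative divisor.
\end{itemize}
\end{definition}

The first two are also defined for the families (a) and (b). We fix $w$ and $\delta$, which are locally constant in families, and omit them from the notation. Note that $N_0$ and $\overline N_0$ are points if $\delta=0$ and are empty otherwise. If $\delta=0$, then $k$ is an integer.

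\begin{lemma}
These are algebraic stacks of finite type.
\end{lemma}
\begin{proof}
Bundles on the universal surface over $\mathfrak F$, with or without framing, form an algebraic stack locally of finite type. Condition (1) is open, since the trivial bundle on $\PP^1$ is rigid. Given (1), condition (2) depends only on the charges of the components, by Lemma~\ref{lem:charge}. It is preserved when double curves are smoothed, so it is open.

Stability of the background is open on each stratum where the tree is constant, so it is constructible. A subsheaf of nonnegative degree of the kind in Section~\ref{sec:facts} specializes to another one. Hence stability is open.

Finally, the charge bounds the number of extra components with a nontrivial bundle. The other extra components are branch points of the tree with its markings, so their number is bounded too. The bundle on each component is bounded by (F2), (F4) and Lemma~\ref{lem:charge}.
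\end{proof}

\section{The properness of the moduli spaces}\label{sec:proper}
In this section $R=\C[\![\varpi]\!]$, with maximal ideal $\mathfrak m$ and fraction field $K$. We allow finite extensions of $K$ without changing the notation.

\subsection{Models and balls}\label{sec:balls}
Let $\mathcal S$ be a smooth family of surfaces over $R$, and let $y$ be a closed point of the special fiber, with coordinates $\zeta=(\zeta_1,\zeta_2)$. A \emph{ball} at $y$ is an ideal
\[
(\zeta_1-c_1,\zeta_2-c_2,\rho),\qquad c_1,c_2,\rho\in\mathfrak m,\quad\rho\neq0 .
\]
We picture it as the set $|\zeta-c|\le|\rho|$. Two balls are nested or disjoint.

Suppose that finitely many distinct sections, called \emph{special points}, are given. A finite set of balls is \emph{saturated} if, for any two of its balls or special points at the same $y$, it contains the smallest ball containing both. The blowup of the product of these ideals is a normal scheme with reduced special fiber, which we call a \emph{model}. The special fiber has one extra component for each ball, with coordinates $(\zeta-c)/\rho$. The special points become disjoint sections of the smooth locus.

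Let $W_K$ be a $K$-point of $\mathfrak F$ lying over an $R$-point of the base. On each component $S$, contract the special curves to special points. An extension of $W_K$ over $R$ is obtained by choosing a model of each contracted component, blowing up the special points, and gluing. The models are as follows.
\begin{itemize}
\item[(i)] If $S$ is extra, a model is given by a nonempty saturated set of balls in $K^2$. Here the centers and radii are arbitrary, and any two balls or special points lie in a smallest common ball. The largest ball in the set determines $\mathcal S=\PP^2_R$.
\item[(ii)] Suppose that $S$ is a cap along whose line expansions are allowed, or the general fiber of (b) with $0\neq s\in\mathfrak m$. Then one ball is prescribed: the unit ball of $K^2$, or the ball of radius $s$ about $x$ in $B_R$. Its plane is replaced by the cap $Y_R$. The balls inside it are taken in $Y_R\setminus\ell$, and the others in $K^2$ or $B_R$.
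\item[(iii)] In the remaining cases the contracted component has a given smooth model $B_R$ or $\hat B_R$, and the balls are taken in it, away from $\ell$.
\end{itemize}
This restates the constructions of \cite{FM,Li1}. The universal Fulton--MacPherson family is a blowup along diagonals, whose ideals pull back to balls. An expansion along a divisor $D$ is a blowup of ideals $(I_D,\rho)$, and these correspond to a chain of concentric balls. The boundary strata are built from the same spaces, one for each component.

An inclusion of saturated sets gives a morphism of models, and any two models have a common refinement. If a bundle is trivial on the double curves, so is its pullback to a refinement, and the pullback is trivial on the new components.

Conversely, suppose that a ball is not prescribed, that its component has at most one special curve, and that the bundle is trivial on this component. In case (i), suppose also that it is not the only ball. Then the ball can be \emph{discarded}. The remaining set is saturated, and the morphism of models contracts a plane to a point or a ruled surface to a line. The bundle descends on the special fiber by (F1), and therefore over $R$, by cohomology and base change.

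\subsection{Extending sections and isomorphisms}

\begin{lemma}\label{lem:pole}
Let $\mathcal E$ be a vector bundle on a model, trivial on the double curves, and let $\sigma$ be a section over the generic fiber. Assume that $\sigma$ is regular at the generic point of the root, or that $\mathcal E$ is framed and $\sigma|_{\ell}$ is regular over $R$. Then $\sigma$ is regular.
\end{lemma}
\begin{proof}
Otherwise, let $e>0$ be the largest order of a pole of $\sigma$ along a component of the special fiber. Choose a component $S$ with this order that is closest to the root. By normality $\varpi^e\sigma$ is regular, and it is nonzero on $S$. It vanishes along $\ell_S$: either it vanishes on the parent of $S$, or $S$ is the framed root.

Now $\mathcal E$ is trivial on $\ell_S$, hence on a general line in $S$. That line meets $\ell_S$, so $\varpi^e\sigma$ vanishes on it. This is a contradiction.
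\end{proof}

The proof uses only general lines, so it also applies when $\mathcal E$ is undefined at finitely many points off the lines $\ell_S$. Embed $GL(V)/G$ as a closed orbit in a representation of $GL(V)$. Applied to the associated vector bundle, the lemma shows that reductions of the structure group to $G$ extend under the same hypotheses. Applied to a map and its inverse, it shows that isomorphisms of $G$-bundles extend.

\begin{lemma}\label{lem:root}
Let $P,P'$ be $G$-bundles on $X_R$ minus finitely many points of the special fiber, with stable backgrounds on that fiber. Every isomorphism $P_K\to P'_K$ extends over the generic point of the special fiber.
\end{lemma}
\begin{proof}
Trivialize both bundles over the strict henselization at that point. By the Cartan decomposition we may take the isomorphism to be $\varpi^\nu$, for a dominant cocharacter $\nu$. Suppose that $\alpha_i(\nu)>0$ for a simple root $\alpha_i$. Let $V'$ be irreducible, with lowest weight a negative multiple of the $i$-th fundamental weight. Its lowest $\nu$-weight space is a line.

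The leading coefficient of $V'_P\to V'_{P'}$ is then a rank one map on the special fiber. Its image, and the image of its transpose, lie generically in the closed orbits. Stability of $P'$ makes the degree of the image negative, and stability of $P$ makes it positive. Hence $\nu=0$.
\end{proof}

\subsection{Creating bubbles}

\begin{lemma}\label{lem:bubble}
Let $\mathcal S$ and $y$ be as in Section~\ref{sec:balls}, and let $P$ be a $G$-bundle on $\mathcal S\setminus y$. After a finite base change, $P$ extends to the model defined by a saturated set of balls at $y$, and the extension is trivial on the double curves.
\end{lemma}
\begin{proof}
It suffices to extend $V_P$ in this way. Indeed, the $G$-structure then extends by Lemma~\ref{lem:pole}. It is constant on each double curve because $GL(V)/G$ is affine.

Let $\mathcal E$ be the reflexive extension of $V_P$ to $\mathcal S$. It is flat over $R$, and its special fiber $\mathcal E_0$ is torsion-free. We use induction on the length $l$ of $\mathcal E_0^{\vee\vee}/\mathcal E_0$, which is unchanged by base change. If $l=0$, then $\mathcal E$ is locally free. Assume $l>0$.

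\emph{Step 1: transfer to the plane.} Identify the completion of $\mathcal S$ at $y$ with that of $\PP^2_R$ at the origin. Let $\mathcal G_0\subset V\otimes\mathcal O_{\PP^2}$ be a subsheaf of colength $l$ with the same completed stalk as $\mathcal E_0$. It is framed, and its framed deformations are unobstructed. The map
\[
\operatorname{Ext}^1(\mathcal G_0,\mathcal G_0(-\ell))\longrightarrow H^0\big(\mathcal Ext^1(\mathcal G_0,\mathcal G_0)\big)
\]
is surjective, because $H^2(\mathcal Hom(\mathcal G_0,\mathcal G_0)(-\ell))=\operatorname{End}V\otimes H^2(\mathcal O(-1))=0$. Thus restriction from framed deformations to deformations of the completed stalk is formally smooth. We obtain $\mathcal G\in\mathcal M(l)(R)$ with the same completed stalk as $\mathcal E$. It is locally free away from the origin of the special fiber.

\emph{Step 2: rescale.} Let $c\in\mathfrak m\oplus\mathfrak m$ be the center of $\mathcal G$. After translation by $c$, the image of $\mathcal G$ in $\mathcal U(l)(R)$ reduces to the vertex. It is not the vertex over $K$, since $\mathcal G_K$ is locally free. The grading is positive, so after a base change there is $\rho\in\mathfrak m$ with the following property. In the coordinates $\zeta'=(\zeta-c)/\rho$, the point of $\mathcal U(l)(K)$ is integral and its reduction is not the vertex.

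By (F4), $\mathcal G_K$ extends to a framed family $\mathcal G'$ on the plane over $R$ with coordinates $\zeta'$. The special fiber $\mathcal G'_0$ has center $0$. If it had a singular point of length $l$, it would map to the vertex. So all its singular points have length less than $l$.

\emph{Step 3: glue.} The blowup of $\PP^2_R$ along $(\zeta-c,\rho)$ maps to the plane with coordinates $\zeta'$, and this map contracts the root to $\ell$. The pullback $\mathcal G''$ of $\mathcal G'$ is therefore locally free along the root and trivial on it. On the root minus its double curve, $\mathcal G$ is trivial too. The identification $\mathcal G_K=\mathcal G''_K$ respects the framings. By the argument of Lemma~\ref{lem:pole}, it is an isomorphism away from the new plane.

By flat descent, $\mathcal G''$ over the completed local ring at $y$ glues to $V_P$ on $\mathcal S\setminus y$. This gives a sheaf on the blowup of $\mathcal S$ along $(\zeta-c,\rho)$, trivial on the double curve. It fails to be locally free only at the singular points of $\mathcal G'_0$. We apply the induction hypothesis at each of them. The resulting set of balls is saturated.
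\end{proof}

If $P$ does not extend over $y$, then some new component has positive charge, since otherwise all the balls could be discarded.

\subsection{Verifying the valuative criterion}

\begin{proposition}\label{prop:val}
Consider a $K$-point of $M$, $N$ or $\overline N$, lying over an $R$-point of the base.
\begin{enumerate}
\item Any isomorphism between the generic fibers of two extensions extends over $R$.
\item For $\overline N$, an extension exists after a finite base change. The same holds for $N$ if the background is trivial and the special points of the root lie over $0\in\PP^2$.
\item For $M$, after a finite base change there is an admissible extension whose special fiber has semistable background.
\end{enumerate}
\end{proposition}
\begin{proof}
We treat the components of $W_K$ one at a time, starting from the root. Once a component has been extended, a trivialization over $R$ along one of its special curves frames the child attached there. So we may consider a single contracted component as in Section~\ref{sec:balls}, which is framed unless it dominates $X$.

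\emph{Existence.} We first extend the background over the generic point of the special fiber. Over $X$ we use (F3). For the root of $N$ we use the trivial bundle. For the other framed components we take a ball in $K^2$ so large that the point of $\mathcal U(l)(K)$ becomes integral. By (F4), $V_{P^\flat}$ extends as a framed sheaf. The $G$-structure extends to its locally free locus by Lemma~\ref{lem:pole}.

In cases (i) and (iii), (F1) now extends $P$ to the smooth model minus finitely many points, none on $\ell$. We apply Lemma~\ref{lem:bubble} at these points.

In case (ii), first do the same for $P^\flat$. Add the prescribed ball, saturate, and forget the balls strictly inside the prescribed one. The bundles $P$ and $P^\flat$ agree away from $E$. So $P$ is now defined everywhere except at finitely many points of the cap, off its line, and possibly along $E$ in the special fiber. Apply (F1) and Lemma~\ref{lem:bubble} on the cap.

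In all cases, saturate with respect to the special points, and then discard balls for as long as possible. The result is admissible. In case (i), a last remaining ball satisfies condition (2) of Definition~\ref{def:adm}, because it has the same charge and the same number of special points as the generic fiber.

\emph{Uniqueness.} Identify the generic fibers of two extensions by the given isomorphism, and pull both back to a common refinement. By Lemmas~\ref{lem:root} and~\ref{lem:pole}, the identification extends to an isomorphism of bundles there. Hence the two extensions have the same balls with a nontrivial bundle.

By admissibility, every other ball is either prescribed or is the smallest one containing two smaller balls or special points. So each of the two sets of balls is the saturation of the same data, and the two extensions coincide.
\end{proof}

\begin{corollary}
The stacks $M_n$, $N_k$ and $\overline N_k$ are separated Deligne--Mumford stacks, and $\overline N_k$ is proper.
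\end{corollary}
\begin{proof}
The automorphism groups are affine. They are proper by Proposition~\ref{prop:val}(1), hence finite.
\end{proof}

\section{The invariants and the gluing formula}\label{sec:inv}

\subsection{The virtual fundamental class}
Let $p:\mathcal W\to M_n$ be the universal surface, with universal bundle $P$. The morphism $M_n\to\mathfrak F$ has the usual obstruction theory $(Rp_*\ad P[1])^\vee$. It is perfect, because the fibers are surfaces and $H^0(W,\ad P)=0$. This defines $[M_n]^{\vir}$, compatibly with base change \cite{BF}.

For the framed spaces, $\ad P$ is replaced by $\ad P(-\ell)$. The complex $R\Gamma(W,\ad P(-\ell))$ is an iterated extension of the complexes $R\Gamma(S,\ad P(-\ell_S))$. Restriction to a general line shows that these have no $H^0$, and, with Serre duality, that they have no $H^2$. By Riemann--Roch, $H^1$ has dimension $2h\,n(P|_S)$. Thus $N_k$ and $\overline N_k$ are smooth over $\mathfrak F$, and for a single target they are smooth of dimension $2hk$. The same computation gives the virtual dimension \eqref{eq:vd} for $M_n$.

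For $\beta\in H^2(Y)$, put
\[
\mu(\beta)=p_*\big(c(P)\cdot\beta\big),
\]
where $\beta$ is pulled back to $\mathcal W$ and $p_*$ is integration along the fibers. The restriction of $P$ to the marking curve of $x_i$ is pulled back from the moduli space. This defines a morphism $\operatorname{ev}_i$ to $BG$, and classes $\operatorname{ev}_i^*f$ for $f\in A$.

\subsection{Avoiding the strictly semistable bundles}
As in \cite{Li0}, we represent $\mu(H)$ by theta divisors associated with curves in $X$.

Consider pairs $(P',J)$ of the following kind. The bundle $P'$ on $X$ is semistable. It is induced from a bundle for the Levi subgroup $L$ of a maximal parabolic, and the line bundles associated with characters of $L$ have degree zero. The set $J\subset X$ is finite, and $n(P')+|J|\le n$.

\begin{lemma}\label{lem:dim}
There are constants $2\le\lambda<2h$ and $b_0$ such that, for all $n$, these pairs are the members of a family over a finite type scheme $\Sigma_n$ with $\dim\Sigma_n<b(n)=\lfloor\lambda n\rfloor+b_0$.
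\end{lemma}
\begin{proof}
The $L$-bundles form a bounded family by (F2), since $G/L$ is affine. Let $\mathfrak l_i$ be the simple factors of $\mathfrak l=\operatorname{Lie}L$, and use the same letters for the associated bundles. The Killing form of $\mathfrak g$ restricts to $\kappa_i$ times that of $\mathfrak l_i$. We have $\kappa_i>1$, because $\mathfrak l_i$ acts nontrivially on $\mathfrak g/\mathfrak l$. If $\xi$ is the Chern class associated with a nontrivial character of $L$, then
\[
2h\,n(P')=-\kappa_0\,\xi^2+\sum_i\kappa_i\,c_2(\mathfrak l_i),\qquad\kappa_0>0 .
\]
The Hodge index theorem gives $\xi^2\le0$, and the Bogomolov inequality gives $c_2(\mathfrak l_i)\geq0$. So $c_2(\mathfrak l)\le\lambda\,n(P')$ for some $\lambda\in[2,2h)$ depending only on $G$.

The bundle $\mathfrak l$ is self-dual and semistable of slope zero. By the Le Potier--Simpson estimate \cite[\S3.3]{HL}, $h^0(\mathfrak l)$ and $h^2(\mathfrak l)$ are bounded independently of $n$. Hence $h^1(\mathfrak l)\le\lambda\,n(P')+O(1)$. Finitely many miniversal families cover all these $L$-bundles, and their dimensions obey the same bound. The set $J$ adds $2|J|\le\lambda(n-n(P'))$ parameters.
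\end{proof}

A \emph{test} is a smooth curve $C$ in a multiple of $|H|$, with a nonzero vector bundle $\mathcal V$ on $C$. It \emph{detects} $(P',J)$ if $C\cap J=\emptyset$ and $H^*(C,V_{P'}\otimes\mathcal V)=0$. This is an open condition on $\Sigma_n$.

Any finite collection of pairs is detected by a single test, whose curve avoids a given finite set. Indeed, the sum of the bundles $V_{P'}$ is semistable on a general curve of high degree \cite[Chapter~7]{HL}. A semistable bundle on a curve has no cohomology after tensoring with a suitable nonzero bundle \cite{Fa}.

Call a sequence of tests \emph{general} if, for every $n'\le n$ and every $i$, the locus in $\Sigma_{n'}$ undetected by any given $i$ of its members is empty or has dimension less than $b(n')-i$. Any general sequence can be prolonged: choose the next test to detect a point on each component of each of these loci. Two general sequences can be prolonged by the same tests. We always take the curves to avoid the images of the markings, and also $x$ when $x$ is blown up.

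For a test, view $\mathcal V$ as a sheaf on $X$, and consider the perfect complex $Rp_*(V_P\otimes^{L}\mathcal V)$ on $M_n$. Its determinant is trivialized off its support. By Grothendieck--Riemann--Roch, its first Chern class is a nonzero multiple of $\mu(H)$. After rescaling we obtain a lift $\tau$ of $\mu(H)$ to cohomology with this support.

\begin{lemma}\label{lem:compact}
For a general sequence of $b(n)$ tests, the intersection of the supports is proper. In the families (a) and (b), it is proper over the open subset of the base where the curves avoid the markings.
\end{lemma}
\begin{proof}
Take a $K$-point of the intersection, and its limit $(W,P)$ from Proposition~\ref{prop:val}(3). By semicontinuity, none of the complexes is acyclic at the limit. We must show that $P^\flat$ is stable.

Suppose not. Let $J_1$ be the set of points of the test curves over which $W$ has extra components. Then $|J_1|\le n-n(P^\flat)$, by Lemma~\ref{lem:charge}.

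Outside a finite set, $P^\flat$ has a reduction of degree zero to a maximal parabolic. Conjugation by a central cocharacter of its Levi subgroup gives a bundle on $X\times\mathbb A^1$ minus finitely many points over $0$. Its general fiber is $P^\flat$, and its background $P'$ over $0$ is induced from the Levi subgroup. The bundle $P'$ is semistable, since $\ad P'$ is the double dual of the graded sheaf of a filtration of $\ad P^\flat$ with quotients of degree zero. Let $J_2$ be the set of points at which this family does not extend. Lemma~\ref{lem:bubble} and the constancy of the charge give $|J_2|\le n(P^\flat)-n(P')$.

Thus $(P',J_1\cup J_2)$ belongs to $\Sigma_n$, and one of the tests $(C,\mathcal V)$ detects it. By semicontinuity along $\mathbb A^1$, we have $H^*(C,V_{P^\flat}\otimes\mathcal V)=0$. Since $W\to X$ is an isomorphism near $C$, this complex is acyclic at $(W,P)$, a contradiction.
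\end{proof}

\subsection{The definition of the invariants}
Let $Y$ be a target over $X$, and let $\gamma$ be a product of classes $\mu(\beta)$ and $\operatorname{ev}_i^*f_i$. For $d>b=b(n)$, define
\begin{equation}\label{eq:int}
\int_{M_n(Y)}\mu(H)^d\gamma:=\deg\big(\tau_1\cdots\tau_b\,\mu(H)^{d-b}\gamma\cap[M_n(Y)]^{\vir}\big),
\end{equation}
using a general sequence of tests.

This number does not depend on the sequence. In a general sequence of length $b+1$, the compactly supported class $\tau_0\cdots\tau_b$ equals $\mu(H)\prod_{i\ne j}\tau_i$ for every $j$. So one test can be exchanged for another. Given two general sequences, prolong them by the same $b$ tests and exchange one test at a time.

The number does not depend on the positions of the markings either. By Lemma~\ref{lem:compact}, it is locally constant in the families (a).

\begin{definition}
Let $z=\beta_1\cdots\beta_e\,u_{i_1}\cdots u_{i_g}$. Then $D^w_{X,n}(H^dz)$ is the integral \eqref{eq:int} for $X$ with $g$ markings and
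\[
\gamma=\mu(\beta_1)\cdots\mu(\beta_e)\cdot\operatorname{ev}_1^*u_{i_1}\cdots\operatorname{ev}_g^*u_{i_g}.
\]
The invariants of $\hat X$ are defined in the same way.
\end{definition}

If there is no strictly semistable bundle of type $w$, then $M_n(Y)$ is proper by Proposition~\ref{prop:val}. No tests are needed, and everything below holds for all $d\ge0$.

\subsection{The gluing formula}
Let $(\C^*)^2$ act on $\C^2$ with tangent weights $\e_1,\e_2$, and let $G$ act by changing the framing. Let $Y$ be a cap, and let $\gamma$ be a product of powers of $\mu(E)$ and classes $\operatorname{ev}_i^*f_i$. Since $\overline N_k(Y)$ is proper, the equivariant integrals in
\[
\Capp_\delta(Y;\gamma)=\sum_kq^k\int_{\overline N_k(Y)}\gamma
\]
are polynomials. More precisely,
\begin{equation}\label{eq:capdeg}
[q^k]\Capp_\delta(Y;\gamma)\in A[\e_1,\e_2]\quad\text{is homogeneous of degree }\deg\gamma-2hk .
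\end{equation}
In particular, $\Capp_0(Y;1)=1$ and
\begin{equation}\label{eq:gap}
\Capp_0(\hat\PP^2;e^{t\mu(E)})=1+O(t^{2h}).
\end{equation}

On $N_k$ we integrate by localization with respect to $\mathbb T=(\C^*)^2\times T$. The next lemma makes this possible. For a cocharacter $m$, let $P_m$ be the framed $T$-bundle on $\hat\PP^2$ whose line bundle for a character $\chi$ is $\mathcal O(\chi(m)E)$.

\begin{lemma}\label{lem:fixed}
At a $\mathbb T$-fixed point of $N_k$, the bundle on the root is pulled back from the trivial bundle on $\PP^2$ or from some $P_m$ on $\hat\PP^2$. The fixed locus is proper. In the family (b), it is proper over $\mathbb A^1$.
\end{lemma}
\begin{proof}
Take $g\in T$ with centralizer $T$. At a fixed point, the bundle on the root has an automorphism that restricts to $g$ on $\ell$. Its image in the affine variety $G/\!\!/G$ is constant, so it is everywhere conjugate to $g$. It therefore defines a framed reduction to $T$, which gives the first statement.

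The special points of the root are fixed by $(\C^*)^2$, so they lie over the origin. The fixed locus is closed, and Proposition~\ref{prop:val}(2) applies to it.
\end{proof}

Let $B_x$ be the target $B$ with markings $\mathbf x$ and $x$.

\begin{proposition}\label{prop:glue}
Let $Y$ and $\gamma$ be as above, and write $\Capp_\delta(Y;\gamma)=\sum_kq^k\gamma_k$.
\begin{enumerate}
\item Let $B=X$ and $d>b(n)$. Let $\eta$ be a product of $\mu(H)^d$, classes $\mu(\beta)$ with $\beta\in H^2(X)$, and classes at the markings $\mathbf x$. Then
\[
\int_{M_n(X\#Y)}\eta\,\gamma=\sum_k\int_{M_{n-k}(X_x)}\eta\,\operatorname{ev}_x^*(\gamma_k|_{\e=0}).
\]
\item Let $B=\PP^2$ and $\mathbf x=\emptyset$. Then, $\mathbb T$-equivariantly,
\[
\int_{N_n(Y)}\gamma=\sum_k\int_{N_{n-k}(\PP^2_x)}\operatorname{ev}_x^*\gamma_k .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
We follow the degeneration argument of \cite{Li2,LW}. Let $M\to\mathbb A^1$ be the moduli space for the family (b). By Lemma~\ref{lem:compact}, the integral over the fiber $M_s$ is independent of $s$. For $s\ne0$ it is the left side of (1).

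At a point of $M_0$, a chain of double curves $\Gamma_0,\dots,\Gamma_e$ separates the root from the cap. Locally on $\mathfrak F$ we have $s=s_0\cdots s_e$, where $s_i$ smooths $\Gamma_i$. By admissibility, each component of the chain, together with the trees attached to it, has positive charge. So the total charges on the cap side of the $\Gamma_i$ are distinct.

Pass to the \'etale stack over $\mathfrak F$ that records the charges. Near the image of $M$, the divisor $s=0$ is then a sum of smooth divisors $\mathfrak F^k$. The divisor $\mathfrak F^k$ is the locus where some $\Gamma=\Gamma_i$ cuts off charge $k$. It is open in the product of the corresponding stacks for $X_x$ and for $Y$ relative to $\ell$. Hence
\[
[M_0]^{\vir}=\sum_k[M^k]^{\vir},
\]
where $M^k$ is the preimage of $\mathfrak F^k$, with the restricted obstruction theory.

Write $W=W_1\cup_\Gamma W_2$ for a point of $M^k$, with $W_2$ the cap side. The stack of trivial bundles on $\Gamma$ is $BG$. So
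\[
M^k=M_{n-k}(X_x)\times_{BG}[\overline N_k(Y)/G],
\]
which is a fiber bundle over $M_{n-k}(X_x)$ with smooth proper fiber $\overline N_k(Y)$. The sequence
\[
0\longrightarrow\ad P|_{W_2}(-\Gamma)\longrightarrow\ad P\longrightarrow\ad P|_{W_1}\longrightarrow0
\]
relates the obstruction theories. Its first term has only $H^1$, which is the tangent space of $\overline N_k(Y)$ over its stack of surfaces. Therefore $[M^k]^{\vir}$ is the flat pullback of $[M_{n-k}(X_x)]^{\vir}$.

The class $\eta$ and the classes $\tau_i$ come from $W_1$, since $W_2$ maps to $x$. The class $\gamma$ comes from $W_2$, since $E$ is disjoint from $W_1$. Integration of $\gamma$ along the fibers gives $\operatorname{ev}_x^*(\gamma_k|_{\e=0})$. This proves (1).

For (2), note that $\PP^2\#Y=Y$. The total moduli space is smooth, and the constructions above are $\mathbb T$-equivariant. Localized integrals over the fibers are independent of $s$, by Lemma~\ref{lem:fixed}, and they commute with proper pushforward. Integration along the fibers now gives $\operatorname{ev}_x^*\gamma_k$.
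\end{proof}

\section{Localization on the framed moduli spaces}\label{sec:loc}

\subsection{The fixed-point contributions}
Let $a\in\mathfrak t$ be the equivariant parameter of $T$, normalized so that $\operatorname{ev}^*f=f(a)$ at the trivial bundle. Define series $Z$ and $\langle f\rangle$, with coefficients in $\Q(\e_1,\e_2,a)$, by
\[
Z=\sum_kq^k\int_{N_k(\PP^2)}1,\qquad Z\cdot\langle f\rangle=\sum_kq^k\int_{N_k(\PP^2_x)}\operatorname{ev}_x^*f\quad(f\in A).
\]
We extend $\langle\,\cdot\,\rangle$ linearly in $\e_1,\e_2,t$ and the powers of $q$. We have $\langle f\rangle=f+O(q)$. Proposition~\ref{prop:glue}(2) for the cap $\PP^2$ gives $\langle1\rangle=1$. Both $Z$ and $\langle f\rangle$ are symmetric in $\e_1,\e_2$.

Let $p_1,p_2\in E$ be the fixed points of $\hat\PP^2$. Their tangent weights are $(\e_1,\e_2-\e_1)$ and $(\e_2,\e_1-\e_2)$, where the first weight is normal to $E$. A superscript $(i)$ means that $(\e_1,\e_2)$ is replaced by the weights at $p_i$.

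Let $l_m$ be the Euler class of $H^1(\hat\PP^2,\ad P_m(-\ell))$. By Riemann--Roch, the summand for a root $\alpha$ has dimension $\alpha(m)(\alpha(m)-1)/2$, and the summand for $\mathfrak t$ is zero. The weights of the summand for $\alpha$ lie in $\alpha(a)+\mathbb Z\e_1+\mathbb Z\e_2$. Hence
\begin{equation}\label{eq:lm}
l_m|_{\e=0}=\prod_{\alpha\in\Delta}\alpha(a)^{\alpha(m)(\alpha(m)-1)/2}.
\end{equation}
Put
\begin{align*}
\omega_m(t)&=\frac{q^{(m,m)/2}\,e^{t((m,a)+(\e_1+\e_2)(m,m)/2)}}{l_m}\prod_{i=1}^2\frac{Z^{(i)}(a+\e_im,qe^{t\e_i})}{Z^{(i)}(a,q)},\\
\Omega_m(t)&=\frac{Z^{(1)}Z^{(2)}}{Z}\,\omega_m(t).
\end{align*}

\begin{lemma}\label{lem:loc}
For $I\subset\{1,2\}$, let $Y_I$ be the cap $\hat\PP^2$ with markings $p_i$, $i\in I$. For $f_i\in A$,
\begin{equation}\label{eq:loc}
\Big\langle\Capp_\delta\Big(Y_I;e^{t\mu(E)}\prod_{i\in I}\operatorname{ev}_i^*f_i\Big)\Big\rangle
=\sum_{m\in\delta}\Omega_m(t)\prod_{i\in I}\langle f_i\rangle^{(i)}(a+\e_im,qe^{t\e_i}).
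\end{equation}
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:glue}(2), $Z$ times the left side is the generating series of integrals over $N_k(Y_I)$. By Lemma~\ref{lem:fixed}, a fixed point of this space consists of a bundle $P_m$ with $m\in\delta$, and two possibly empty fixed trees of extra components over $p_1$ and $p_2$. Let their charges be $k_1$ and $k_2$.

The moduli of the tree over $p_i$ depend only on the tangent plane at $p_i$ and on the fiber of $P_m$ there. That fiber has equivariant parameter $a+\e_im$. So the fixed locus for $(m,k_1,k_2)$ is a product. Its $i$-th factor is the fixed locus of $N_{k_i}(\PP^2_x)$ if $i\in I$, and of $N_{k_i}(\PP^2)$ otherwise, with the torus reparametrized accordingly.

In $K$-theory the tangent bundle is the tangent complex of $\mathfrak F$ minus $Rp_*\ad P(-\ell)$. The first term is a sum of local terms at $p_1$ and $p_2$. The second is the sum of the contributions of the root and of the two trees. Hence the Euler class of the normal bundle is $l_m$ times the product of the Euler classes for the two factors.

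Finally, the tree over $p_i$ contributes $\e_ik_i$ to $\mu(E)$. The root contributes
\[
\int_Ec(P_m)=-\frac{(a+\e_1m,a+\e_1m)-(a+\e_2m,a+\e_2m)}{2(\e_2-\e_1)}=(m,a)+\frac{(\e_1+\e_2)(m,m)}2 .
\]
The total charge is $(m,m)/2+k_1+k_2$. Summing over $m,k_1,k_2$ gives \eqref{eq:loc}.
\end{proof}

\subsection{The prepotential}
Call a series \emph{regular} if its coefficients lie in the localization of $\Q(\mathfrak t)[\e_1,\e_2]$ at the ideal $(\e_1,\e_2)$. This ring is factorial. It is preserved by the invertible substitutions above, and $l_m$ is a unit in it by \eqref{eq:lm}. The induction in the next proof is that of \cite{NY1}.

\begin{proposition}\label{prop:F}
The series $\mathcal F=\e_1\e_2\log Z$ and $\Omega_m(t)$ are regular. We have $\mathcal F|_{\e=0}=F$ and
\begin{equation}\label{eq:Omega}
\Omega_m(t)|_{\e=0}=\exp\Big(-\frac{t^2}2\theta^2F\Big)\frac{c_me^{tv_m}}{\Theta_0(0)} .
\end{equation}
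\end{proposition}
\begin{proof}
Take $I=\emptyset$ and $\delta=0$ in \eqref{eq:loc}. By \eqref{eq:gap} and $2h\ge4$,
\begin{equation}\label{eq:bl}
\sum_{m\in Q^\vee}\Omega_m(t)=1+O(t^4).
\end{equation}
The product of ratios in $\omega_m$ equals $\exp\big((\Xi_1-\Xi_2)/(\e_2-\e_1)\big)$, where
\[
\Xi_i=\frac{\mathcal F^{(i)}(a+\e_im,qe^{t\e_i})-\mathcal F^{(i)}(a,q)}{\e_i}.
\]
Write $\mathcal F=\sum_{k\ge1}\mathcal F_kq^k$. A regular $\mathcal F_j$ makes a regular contribution to $\Xi_i$. It also makes a regular contribution to $(\Xi_1-\Xi_2)/(\e_2-\e_1)$, because exchanging $\e_1$ and $\e_2$ exchanges $\Xi_1$ and $\Xi_2$.

Suppose that $\mathcal F_j$ is regular for $j<k$. By \eqref{eq:bl}, the coefficients of $tq^k$ and $t^2q^k$ in $\sum_{m\in Q^\vee}\omega_m(t)$ vanish. The function $\mathcal F_k$ enters them only through $m=0$, and all other terms are regular. So
\[
\frac{\mathcal F_k^{(1)}-\mathcal F_k^{(2)}}{\e_2-\e_1}\qquad\text{and}\qquad\frac{\e_1\mathcal F_k^{(1)}-\e_2\mathcal F_k^{(2)}}{\e_2-\e_1}
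\]
are regular. Multiplying the first by $\e_1$ and subtracting the second gives $\mathcal F_k^{(2)}$. By induction $\mathcal F$ is regular, and hence so is every $\omega_m$. By \eqref{eq:bl},
\[
\Omega_m(t)=\omega_m(t)\Big/\sum_{m'\in Q^\vee}\omega_{m'}(0).
\]
The denominator is $1+O(q)$, so $\Omega_m$ is regular.

The coefficients of $Z$ are homogeneous of even degree. They are also even in $a$, because a Chevalley involution of $G$ acts on $N_k(\PP^2)$ and inverts $T$. So they are even in $(\e_1,\e_2)$, and $\mathcal F=F'+O(\e^2)$, where $F'=\mathcal F|_{\e=0}$. Taylor expansion gives
\[
\frac{\Xi_1-\Xi_2}{\e_2-\e_1}\Big|_{\e=0}=-\frac12(\partial_m+t\theta)^2F'.
\]
Together with \eqref{eq:lm}, this proves \eqref{eq:Omega} with $F'$ in place of $F$. The coefficient of $t^2$ in \eqref{eq:bl} now says that $F'$ satisfies \eqref{eq:F}. Hence $F'=F$.
\end{proof}

\begin{remark}\label{rmk:SW}
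Although we do not use it, $Z$ is the partition function of \cite{BE}. We may take $G$ simply connected. Framed bundles on $\PP^2$ itself are dense in the smooth stack $N_k(\PP^2)$, and $P\mapsto V_P$ maps them to an affine variety $\mathcal U(l)$. By the proof of Proposition~\ref{prop:val}, a $K$-point of this open part has a limit in $N_k(\PP^2)$ exactly when its image is integral. So the map extends to a proper morphism on $N_k(\PP^2)$, birational onto the closure of the space of framed $G$-bundles. Thus $Z$ is the series of equivariant volumes of the Uhlenbeck spaces of \cite{BFG}. By the main theorem of \cite{BE}, $F$ is the instanton part of the Seiberg--Witten prepotential of the Toda system of the dual affine Lie algebra.
\end{remark}

\subsection{The expectation values}
For $f,g\in A$, define
\[
f\star g=\Capp_0(Y_{\{1,2\}};\operatorname{ev}_1^*f\cdot\operatorname{ev}_2^*g)|_{\e=0}\in A[q],
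\]
and extend this bilinearly over $\Q[q]$. Then $f\star g=fg+O(q)$. By \eqref{eq:capdeg}, the operation is homogeneous if $\deg q=2h$.

\begin{proposition}\label{prop:vev}
For every $f\in A$, the series $\langle f\rangle$ is regular. Its value $\langle f\rangle_0$ at $\e=0$ satisfies
\[
\langle u_i\rangle_0=U_i,\qquad\langle f\star g\rangle_0=\langle f\rangle_0\langle g\rangle_0 .
\]
\end{proposition}
\begin{proof}
Let $k\geq1$, and suppose that $[q^j]\langle g\rangle$ is regular for all $g\in A$ and $j<k$. Take the coefficient of $tq^k$ in \eqref{eq:loc}, with $\delta=0$, $I=\{1\}$ and $f_1=f$. The class $\mu(E)$ vanishes on the point $\overline N_0$, so the coefficient of $t$ in the cap is $O(q)$. Thus the left side is regular.

On the right side, $[q^k]\langle f\rangle$ enters only through $m=0$, as $k\e_1[q^k]\langle f\rangle^{(1)}$. The other terms are regular. Hence $\e_1[q^k]\langle f\rangle$ is regular. By symmetry so is $\e_2[q^k]\langle f\rangle$. Since the local ring is factorial, $[q^k]\langle f\rangle$ is regular.

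Now take $f=u_i$. By \eqref{eq:deg} we have $\deg u_i+1<2h$. So the coefficient of $t$ in the cap vanishes, by \eqref{eq:capdeg}. Also $\sum_m\Omega_m'(0)=0$ by \eqref{eq:bl}. After division by $\e_1$, the coefficient of $t$ in \eqref{eq:loc} therefore reads
\[
\sum_{m\in Q^\vee}\Big(\Omega_m'(0)\,\frac{\langle u_i\rangle^{(1)}(a+\e_1m)-\langle u_i\rangle^{(1)}(a)}{\e_1}+\Omega_m(0)\,\theta\langle u_i\rangle^{(1)}(a+\e_1m)\Big)=0 .
\]
At $\e=0$ this is \eqref{eq:U}, by \eqref{eq:Omega}. Hence $\langle u_i\rangle_0=U_i$.

Finally, take $\delta=0$, $I=\{1,2\}$, $t=0$ and $\e=0$ in \eqref{eq:loc}. Since $\sum_m\Omega_m(0)=1$, this gives $\langle f\star g\rangle_0=\langle f\rangle_0\langle g\rangle_0$.
\end{proof}

\section{The blowup formula}\label{sec:formula}

\subsection{The universal series}
Define a $\Q[q]$-linear map $\Phi:\Q[u_1,\dots,u_r][q]\to A[q]$ by $\Phi(1)=1$ and
\[
\Phi(u_{i_1}u_{i_2}\cdots u_{i_g})=u_{i_1}\star\big(u_{i_2}\star(\cdots\star(u_{i_g}\star1))\big),\qquad i_1\le\dots\le i_g .
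\]
It is homogeneous and reduces to the identity modulo $q$, so it is bijective. We extend it linearly over $q^{1/2h}$. By Proposition~\ref{prop:vev},
\begin{equation}\label{eq:Phi}
\langle\Phi(f)\rangle_0=f(U_1,\dots,U_r).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Define the polynomials by
\begin{equation}\label{eq:defB}
\sum_kB_{\delta,j,k}\,q^k=\Phi^{-1}\big(\Capp_\delta(\hat\PP^2;\mu(E)^j)|_{\e=0}\big).
\end{equation}
They have the stated degrees by \eqref{eq:capdeg}. Take $I=\emptyset$ and $\e=0$ in \eqref{eq:loc}. By \eqref{eq:Phi} and \eqref{eq:Omega}, the result is \eqref{eq:B}. The polynomials are unique because $U_i=u_i+O(q)$ and the $u_i$ are algebraically independent.
\end{proof}

\subsection{The formula for a projective surface}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $n$ and $d>b(n)$. We work modulo powers of $q$ greater than $n$. Since $b$ is nondecreasing, all integrals below are defined. We may assume that $z$ is a monomial. Let $\eta$ be the class corresponding to $H^dz$, with its markings. For $f_1,\dots,f_g\in A$, introduce $g$ further markings and put
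\[
[f_1,\dots,f_g]_X=\sum_{n'\le n}q^{n'}\int_{M_{n'}(X)}\eta\cdot\operatorname{ev}_1^*f_1\cdots\operatorname{ev}_g^*f_g .
\]
Extend this linearly in the powers of $q$. Define $[f_1,\dots,f_g]_{\hat X}$ in the same way, with $\delta=0$.

Apply Proposition~\ref{prop:glue}(1) with $\gamma=1$ to the unmarked caps $\PP^2$ and $\hat\PP^2$. This gives
\begin{equation}\label{eq:unit}
[f_1,\dots,f_g]_X=[f_1,\dots,f_g,1]_X=[f_1,\dots,f_g]_{\hat X}.
\end{equation}
On $\hat X$ we may move the last two markings to $p_1,p_2\in E$. The cap $Y_{\{1,2\}}$ then gives
\begin{equation}\label{eq:merge}
[f_1,\dots,f_{g-1},f_g]_X=[f_1,\dots,f_{g-1}\star f_g]_X .
\end{equation}
By \eqref{eq:unit} and repeated use of \eqref{eq:merge}, for every polynomial $f$ in the $u_i$,
\begin{equation}\label{eq:one}
\sum_{n'\le n}q^{n'}D^w_{X,n'}(H^dzf)=[\Phi(f)]_X .
\end{equation}

Now apply Proposition~\ref{prop:glue}(1) to the unmarked cap $\hat\PP^2$, with type $\delta$ and $\gamma=\mu(E)^j$. Using \eqref{eq:defB} and then \eqref{eq:one}, we obtain
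\begin{align*}
\sum_{n'\le n}q^{n'}D^{w,\delta}_{\hat X,n'}(H^dzE^j)
&=\sum_kq^k\,[\Phi(B_{\delta,j,k})]_X\\
&=\sum_k\sum_{n'\le n}q^{n'+k}D^w_{X,n'}(H^dz\,B_{\delta,j,k}).
\end{align*}
The coefficient of $q^n$ is the asserted formula.
\end{proof}

\end{document}
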